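\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\rand}{\partial X}
\newcommand{\ganz}{\overline{X}}
\newcommand{\Lim}{L_\Gamma}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Is}{Is}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Rank rigidity for groups with full limit set]{Rank rigidity and closed rank one geodesics for groups with full limit set}
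\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53C24, 53C35; Secondary: 37D40, 22E40.}
\keywords{Rank rigidity, rank one manifolds, limit set, Tits boundary, holonomy.}

\begin{document}

\begin{abstract}
Let $X$ be a Hadamard manifold admitting a group of isometries whose limit set is the whole boundary. We prove that $X$ has a geodesic without perpendicular parallel Jacobi fields unless it is a Riemannian product or a symmetric space of higher rank. This is the Riemannian case of the diameter rigidity conjecture of Ballmann and Buyalo. The proof uses no recurrence of the geodesic flow. We also show that the companion closing conjecture for groups with full limit set is false, already for a discrete group acting on a homogeneous $5$-manifold. Finally, every Hadamard manifold with a weak rank one geodesic has a strong rank one geodesic, which answers a question of Link and Picaud.
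\end{abstract}

\maketitle

\section{Introduction}
\subsection{Problem, motivations and results}

Let $X$ be a Hadamard manifold with geometric boundary $\rand$, and let $\Gamma\subset\Is(X)$ be a group with limit set $\Lim\subset\rand$. The \emph{rank} of a geodesic is the dimension of its space of parallel Jacobi fields, and the rank of $X$ is the least rank of a geodesic. A geodesic is \emph{strong rank one} if its rank is one. It is \emph{weak rank one} if it bounds no flat half plane.

Link and Picaud \cite{LP} proved the Hopf--Tsuji--Sullivan dichotomy for non-elementary quotients $X/\Gamma$ with a closed strong rank one geodesic. In finite volume this hypothesis excludes only the obvious exceptions. Indeed, by the rank rigidity theorem of Ballmann \cite{Ba85} and Burns--Spatzier \cite{BS}, in the form given by Eberlein and Heber \cite{EH}, such a quotient has a closed strong rank one geodesic unless $X$ is a product or a symmetric space of higher rank. In infinite volume, which is where the dichotomy is of interest, three questions arise.
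\begin{itemize}
\item Is an irreducible $X$ of higher rank symmetric?
\item Does a weak rank one geodesic force a strong rank one geodesic?
\item Does a rank one geodesic force a closed one?
\end{itemize}
The last two are raised in the introduction of \cite{LP}.

Ballmann and Buyalo \cite{BB} proposed the condition $\Lim=\rand$ as the natural replacement for finite volume. They made two conjectures about locally compact CAT$(0)$ spaces with such a group. \emph{Diameter rigidity} predicts that a geodesically complete space in which every geodesic bounds a flat half plane is a product, a symmetric space or a Euclidean building. The \emph{closing conjecture} predicts that, for discrete $\Gamma$, a weak rank one geodesic forces a $\Gamma$-periodic one. We settle both for Riemannian manifolds. The first is true.

\begin{main}
Let $X$ be a Hadamard manifold and $\Gamma\subset\Is(X)$ any group with $\Lim=\rand$. If $X$ has rank at least two, in particular if every geodesic bounds a flat half plane, then $X$ is a non-trivial Riemannian product or a symmetric space of rank at least two.
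\end{main}

For manifolds this was known when $\Gamma$ satisfies the duality condition, that is, when the geodesic flow is non-wandering modulo $\Gamma$ \cite{EH,Ba95}. It was also known for homogeneous $X$, by a different and algebraic argument of Heber \cite{He}. Both hypotheses imply $\Lim=\rand$, and the Main Theorem gives a common proof. In dimension three no group is needed, by Bettiol and Schmidt \cite{BeS}. Stadler \cite{St1,St2} proved rigidity for CAT$(0)$ spaces of higher rank which contain a suitable periodic flat; we refer to his papers for the singular case, which we do not treat.

The group enters only in the last step. The substance of the proof is a statement about all manifolds of higher rank. We call a vector \emph{regular} if its geodesic has the least possible rank, and write $\ganz=X\cup\rand$.

\begin{theorem}\label{structure}
Let $X$ be a Hadamard manifold of rank at least two, and let $O\subset\ganz$ be a neighborhood of the end point of a regular vector. There is an open set $U\subset O$ which meets $\rand$ and has one of the following properties.
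\begin{enumerate}
\item[(a)] $U\cap X$ is connected and its restricted holonomy group is not transitive on the unit sphere.
\item[(b)] The cone topology and the Tits topology agree on $U\cap\rand$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{analytic}
Let $X$ be a real analytic Hadamard manifold of dimension $n$ and rank at least two. If its Tits boundary has no open subset homeomorphic to $\RR^{n-1}$, then $X$ is a product or a symmetric space of rank at least two.
\end{corollary}

We have not been able to remove the assumption on the Tits boundary here. The second question has a positive answer, again with no group.

\begin{theorem}\label{weakstrong}
The end points of a weak rank one geodesic in a Hadamard manifold can be approximated by the end points of strong rank one geodesics.
\end{theorem}

The third question has a negative answer, and the closing conjecture fails.

\begin{theorem}\label{closing}
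There are a homogeneous Hadamard manifold $X$ of dimension five and a discrete free group $\Gamma\subset\Is(X)$ with $\Lim=\rand$ such that $X$ has strong rank one geodesics, but $X/\Gamma$ has no closed weak rank one geodesic.
\end{theorem}

By \cite[Lemma III.3.2]{Ba95} this group does not satisfy the duality condition. So the Main Theorem cannot be reduced to \cite{EH} by deducing duality from $\Lim=\rand$, even for discrete groups. Our $\Gamma$ is infinitely generated and fixes a point of $\rand$; the example says nothing about cocompact actions on singular spaces.

\subsection{Structure of the proof and comments}

The local theory of parallel Jacobi fields is taken from Ballmann, Brin and Eberlein \cite{BBE}. The plan of finding a first integral and then applying the Berger--Simons theorem is Ballmann's \cite{Ba85}, and builds on \cite{BBS}. Those proofs use recurrence to show that regular vectors lie in flats and that asymptotic flats share Weyl chambers. We proceed as follows instead.
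\begin{enumerate}
\item[\bf 1)] Convexity alone shows that a regular vector lies in a complete flat (Proposition~\ref{flats}). The same argument gives Theorem~\ref{weakstrong}.
\item[\bf 2)] The variations of this flat through flats form a finite dimensional space $V$. Each line of the flat defines a skew form on $V$, the Wronskian. In a given plane these forms depend projectively on the line, so there is also a form $\rho$ attached to the line at infinity. In a symmetric space $\rho=0$.
\item[\bf 3)] If $\rho$ is non-degenerate, the variations satisfy a system which is elliptic up to the line at infinity. Unique continuation shows that two nearby flats cannot share an arc at infinity. Invariance of domain then gives alternative (b).
\item[\bf 4)] If $\rho$ is always degenerate, an open set of flats contain a wall. An affine function on a convex hull shows that the wall does not rotate as the flat varies. The angle to the wall is then invariant under parallel transport, which gives alternative (a).
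\item[\bf 5)] A limit point in $U$ transfers (a) to all of $X$, and turns (b) into a splitting.
\end{enumerate}

Section~\ref{prelim} collects the results we quote. Steps 1) to 5) occupy Sections~\ref{secflats} to~\ref{secrigid}. Section~\ref{secexample}, which is independent of them, contains the proof of Theorem~\ref{closing}.

\section{Preliminaries and notations}\label{prelim}

Our general reference is \cite{Ba95}. Metrics are smooth and $n=\dim X$. For $v$ in the unit tangent bundle $SX$, let $\sigma_v$ be its geodesic and $v^\pm=\sigma_v(\pm\infty)$. Let $\FF(v)$ be the space of initial values of parallel Jacobi fields along $\sigma_v$. Two vectors are \emph{parallel} if their geodesics stay at bounded distance for all times. The geodesics then coincide as sets or bound a flat strip. The union $P(v)$ of the geodesics parallel to $\sigma_v$ is closed and convex, and splits off a line.

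The Tits metric $\Td$ is invariant under isometries and its topology is finer than the cone topology. On the boundary of a flat it is the Euclidean angle.

We use two convexity facts throughout. First, the norm of a Jacobi field $Y$ is convex, and $(|Y|^2)''\ge2|Y'|^2$. Hence a Jacobi field bounded on $\RR$ is parallel. Second, a convex function on $\RR^k$ which is bounded above on one ray of direction $w$ is non-increasing on every line of direction $w$. Such directions $w$ form a closed convex cone.

\begin{lemma}\label{kernels}
In a smooth vector bundle, let $K$ be the common kernel of a family of smooth linear forms. Then the dimension of $K$ is upper semicontinuous. Near a point where it is locally constant, $K$ is a smooth subbundle defined by finitely many of the forms.
\end{lemma}
\begin{proof}
Finitely many forms define $K$ at a given point. Nearby, their kernel contains $K$ and its dimension does not increase.
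\end{proof}

This applies to $\FF(v)$, which is defined by the conditions $R(E(t),\dot\sigma_v(t))\dot\sigma_v(t)=0$, $t\in\RR$, on a parallel field $E$. We also need the following known results.

\begin{lemma}[{Ballmann \cite[Lemmas III.3.1 and III.3.3]{Ba95}}]\label{ballmann}
Let $\sigma$ be a weak rank one geodesic. Every geodesic whose end points are close enough to those of $\sigma$ is weak rank one. An isometry which translates $\sigma$ non-trivially fixes no point of $\rand$ other than $\sigma(\pm\infty)$.
\end{lemma}

\begin{theorem}[de Rham, Berger \cite{Be}, Simons \cite{Si}]\label{berger}
A complete simply connected Riemannian manifold of dimension at least two whose holonomy group is not transitive on the unit sphere is a product or a symmetric space of rank at least two.
\end{theorem}

\begin{theorem}[{Carleman \cite{Ca}; see \cite[Section 2]{FHS}}]\label{carleman}
Let $u$ be a Lipschitz map from a connected open subset of $\CC$ to $\CC^m$ with $|\bar\partial u|\le C|u|$ almost everywhere. If $u$ vanishes on a non-empty open set, then $u=0$.
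\end{theorem}

\section{Flats through geodesics of minimal rank}\label{secflats}

\begin{proposition}\label{flats}
Let $W\subset SX$ be a non-empty open set which contains every vector parallel to one of its elements. Let $j$ be the least rank in $W$, and $W_j\subset W$ the set where it is attained. Then $W_j$ is open and $\FF$ is smooth on it. For $v\in W_j$, all vectors parallel to $v$ lie in $W_j$, and $P(v)$ is a $j$-flat.
\end{proposition}

\begin{proof}
Openness and smoothness follow from Lemma~\ref{kernels}. Let $v\in W_j$ have foot point $p$.

\emph{Step 1: local structure.} Consider a curve in $W_j$ which is a parallel vector field along its foot point curve, and whose foot point moves in directions belonging to $\FF$. The corresponding Jacobi fields are parallel, so all vectors on the curve are parallel to each other. By flowing from $v$ along such curves we find a $j$-dimensional submanifold through $p$ inside $P(v)$. Conversely, flat strips give parallel Jacobi fields, so $P(v)\subset\exp_p\FF(v)$. Thus, near the foot point of any $v'\in W_j$ parallel to $v$, the convex set $P(v)$ is a totally geodesic submanifold with tangent space $\FF(v')$.

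\emph{Step 2: the rank does not jump.} Suppose some vector parallel to $v$ is not in $W_j$. Then there is a flat strip
\[
\varphi(t,s)=\exp_p(tv+se),\qquad t\in\RR,\quad 0\le s\le s_0,
\]
whose lines $c_s=\varphi(\cdot,s)$ have rank $j$ for $s<s_0$ and greater rank for $s=s_0$. For $s<s_0$ the tangent spaces of $P(v)$ form a parallel subbundle $T$ along the strip. It is invariant under $R(\cdot,u)u$ for all $u$ tangent to the strip. By continuity $T$ extends with these properties to the closed strip.

Let $J$ be a Jacobi field along $c_0$ perpendicular to $T$. Realize it by a curve $v_\ep\in W_j$, choose $e_\ep\in\FF(v_\ep)$ smoothly with $e_0=e$, and put $\varphi_\ep(t,s)=\exp(tv_\ep+se_\ep)$. Fix $s_1<s_0$. For small $\ep$ the parallel translates of $v_\ep$ along $\varphi_\ep(0,s)$, $s\le s_1$, stay in $W_j$. The set of $s$ up to which they are parallel to $v_\ep$ is closed, and it is open by Step 1. Hence $\varphi_\ep$ is an affine parametrization of a flat strip on $\RR\times[0,s_1]$.

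Let $Y$ be the component perpendicular to $T$ of $\partial_\ep\varphi_\ep|_{\ep=0}$. It extends $J$ and is a Jacobi field along every segment with $s<s_0$. By continuity the same holds on the closed strip, so $|Y|$ is convex there. Extending a basis in this way, we get a space $V$ of such fields which restricts isomorphically to the Jacobi fields along $c_0$ perpendicular to $T$.

Suppose that $Y\in V$ is bounded on $c_{s_0}$. Every point with $0<s<s_0$ lies on a segment from $\varphi(0,0)$ to $c_{s_0}$, so $Y$ is bounded on the whole strip. Then it is parallel along $c_0$ and perpendicular to $\FF(v)$, hence $Y=0$. It follows that restriction to $c_{s_0}$ is injective on $V$. By dimension it is onto the Jacobi fields perpendicular to $T$, and none of these except $0$ is bounded. So $c_{s_0}$ has rank at most $j$, a contradiction.

\emph{Step 3: flatness.} By Steps 1 and 2, $P(v)$ is a complete totally geodesic submanifold. For a unit vector $w\in\FF(v)$, the space $\FF(w)$ is the direct sum of its parts tangent and normal to $P(v)$. If $w$ is close to $v$, then $\FF(w)$ is close to $\FF(v)$, so the normal part vanishes and $\FF(w)=\FF(v)$. Thus $R(e,w)w=0$ for all $e\in\FF(v)$ and an open set of $w\in\FF(v)$. So $P(v)$ is flat at $p$, and likewise at each of its points.
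\end{proof}

\begin{proof}[Proof of Theorem~\ref{weakstrong}]
Let $W$ be the set of vectors with end points in small open neighborhoods of the two given points. By Lemma~\ref{ballmann}, no vector of $W$ lies in a $2$-flat. Proposition~\ref{flats} forces $j=1$.
\end{proof}

\section{Jacobi fields along a regular flat}\label{secjacobi}

In Sections~\ref{secjacobi} to~\ref{secdeg} we assume that $X$ has rank $k$ with $2\le k<n$, and put $m=n-k$. We apply Proposition~\ref{flats} with $W=SX$.

Fix a regular vector $v_0$. Choose a $2m$-dimensional submanifold $\TT\subset SX$ of regular vectors through $v_0$ whose tangent space at $v_0$ corresponds to the Jacobi fields perpendicular to $P(v_0)$. Choose a smooth orthonormal frame $f_1(t)=t,f_2(t),\dots,f_k(t)$ of $\FF(t)$ for $t\in\TT$. Then
\[
\Phi_t(x)=\exp\Big(\sum_i x_if_i(t)\Big)
\]
is an isometry from $\RR^k$ onto the flat $F_t=P(t)$, and we use it to identify the two. Let $e_1$ be the first basis vector of $\RR^k$.

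The variation field of $\Phi_t$ in a direction $\dot t\in T_t\TT$ is a Jacobi field along every line of $F_t$, and so are its tangential and normal parts. The tangential part is a Killing field of $\RR^k$; let $\Theta(\dot t)\in\mathfrak{so}(k)$ be its linear part. The normal parts form a vector space $V_t$. For a curve $(t,w)$ in $\TT\times\RR^k$ put
\[
Dw=\dot w+\Theta(\dot t)w .
\]
This is a metric connection on $\TT\times\RR^k\to\TT$. For any curve $x$ in $\RR^k$, the vector $Dw$ is the component tangent to $F_t$ of the covariant derivative of $d\Phi_t(x)w$.

After shrinking $\TT$, we can choose an open ball $\Omega\subset S^{k-1}$ around $e_1$ with the following property. For $t\in\TT$ and $w\in\Omega$ the line $\RR w\subset F_t$ is regular, and taking normal parts on this line maps $T_t\TT$ isomorphically onto the Jacobi fields along it which are normal to $F_t$. We identify $T_t\TT$ with $V_t$.

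Now fix $t$, write $V=V_t$, and give $V$ an auxiliary Euclidean norm $\|\cdot\|$. For $Y\in V$ the function $|Y|$ is convex on $\RR^k$. For $w\neq0$ and $x\in\RR^k$ put
\begin{align*}
V_w&=\{Y\in V:\nabla_wY=0\text{ on }\RR^k\},\\
E(w)&=\{Y\in V: |Y|\text{ is bounded on }\RR_+w\},\\
L_x&=\{Y\in V:Y(x)=0\}.
\end{align*}
By convexity, $V_w=E(w)\cap E(-w)$, and a field bounded on one line of direction $w$ lies in $V_w$. A line is \emph{focal} if some non-zero $Y\in V$ vanishes identically on it. On a non-focal line, $V$ restricts isomorphically to the normal Jacobi fields.

For $w\in\Omega$ we have $V_w=0$, so no line of direction $w$ is focal. Hence the spaces $L_x$ form a smooth subbundle $L$ of $\RR^k\times V$ of rank $m$. It also follows that
\[
\Xi:\TT\times\RR^k\times\Omega\to SX,\qquad \Xi(t,x,w)=d\Phi_t(x)w,
\]
is a local diffeomorphism. Indeed, its differential is injective and the dimensions agree.

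Define skew forms on $V$ by
\[
\omega^x_w(Y,Z)=\langle\nabla_wY,Z\rangle(x)-\langle Y,\nabla_wZ\rangle(x).
\]
This is the Wronskian on the line $x+\RR w$. It is constant along that line, and non-degenerate if the line is not focal. A $1$-form on $\RR^k$ with this constancy property is dual to a Killing field. Hence
\begin{equation}\label{killing}
\omega^x_w=\omega^0_w+\rho(x,w),
\end{equation}
where $\rho(x,w)$ is a skew form on $V$ which is bilinear and antisymmetric in $x$ and $w$. For a plane $\Pi\subset\RR^k$ through $0$ with orthonormal basis $w_0,w_1$ we write $\rho_\Pi=\rho(w_0,w_1)$. Its sign plays no role.

The space $L_x$ is isotropic for every $\omega^x_w$. The space $E(w)$ is isotropic for $\omega^x_w$ for every $x$, because its elements are bounded and have square integrable derivative on the ray $x+\RR_+w$. By \eqref{killing},
\begin{equation}\label{isotropic}
E(w)\text{ is isotropic for }\rho_\Pi\text{ whenever }w\in\Pi.
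\end{equation}

Let $z:\RR^k\to V$ be a smooth local section of $L$. Differentiating the identity which says that the field $z(x)$ vanishes at $x$, we get
\begin{equation}\label{star}
\big\langle(\partial_wz)(x),Y(x)\big\rangle=-\omega^x_w(z,Y)\qquad\text{for all }Y\in V .
\end{equation}
Here $\partial_wz$ is the ordinary derivative of $z$ at $x$, an element of $V$, and $(\partial_wz)(x)$ is its value at $x$. So $\partial_wz$ modulo $L_x$ is obtained from the covector $\omega^x_w(z,\cdot)$ by a linear map which does not depend on $w$.

The next lemma extends $L$ to the line at infinity of a plane.

\begin{lemma}\label{lipschitz}
Let $w_\theta$ parametrize the unit circle of a plane $\Pi$ by angle. Fix $x_0\in\RR^k$ and put $L(\theta,s)=L_{x_0+w_\theta/s}$. Suppose that the line $x_0+\RR w_{\theta_0}$ is not focal. Then, for $\theta$ near $\theta_0$ and $0<s\le1$, every smooth section $z$ satisfies
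\[
\dist(\partial_sz,L)\le C\|z\|,\qquad
\dist(\partial_\theta z,L)\le C\big(\|\rho_\Pi(z,\cdot)\|+s\|z\|\big).
\]
In particular $L$ has a Lipschitz extension to $s=0$. Moreover $L(\theta,0)=E(w_\theta)$.
\end{lemma}

\begin{proof}
Put $r=1/s$ and $x=x_0+rw_\theta$. For $Y\in L_{x_0}$, convexity and the hypothesis give
\[
|Y(x)|\ge r|\nabla_{w_\theta}Y(x_0)|\ge cr\|Y\|
\]
with $c>0$ independent of $\theta$ near $\theta_0$. Hence $V=L_{x_0}\oplus L_x$, and $|Y(x)|\ge cr\dist(Y,L_x)$ for all $Y\in V$. In \eqref{star} take for $Y$ the shortest representative of $\partial_wz$ modulo $L_x$. This gives
\[
\dist(\partial_wz,L_x)\le (cr)^{-2}\|\omega^x_w(z,\cdot)\| .
\]
Now $\partial_s$ is the derivative in the direction $-r^2w_\theta$, and $\partial_\theta$ the derivative in the direction $rw_\theta'$. By \eqref{killing}, $\omega^x_{w_\theta}=\omega^{x_0}_{w_\theta}$ and $\omega^x_{w'_\theta}=\omega^{x_0}_{w'_\theta}\pm r\rho_\Pi$. The two estimates follow.

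The norm of a field in $L_x$ is non-increasing on the segment from $x_0$ to $x$. Hence $L(\theta,0)\subset E(w_\theta)$. Equality holds because $E(w_\theta)\cap L_{x_0}=0$.
\end{proof}

For $w\in\Omega$ we obtain $\dim E(\pm w)=m$ and $V=E(w)\oplus E(-w)$.

\section{The non-degenerate case and the Tits topology}\label{secnondeg}

\begin{proposition}\label{unique}
Let $\Pi$ be a plane containing $w_0\in\Omega$ such that $\rho_\Pi$ is non-degenerate. Then $E(w)\cap E(w_0)=0$ for all $w\in\Pi\cap\Omega$ other than $w_0$.
\end{proposition}

\begin{proof}
Let $Y\in E(w)\cap E(w_0)$. Then $Y\in E(w')$ for all $w'$ in the arc $I$ between $w$ and $w_0$. By \eqref{isotropic}, the covector $\beta_0=\rho_\Pi(Y,\cdot)$ annihilates $E(w')$ for all $w'\in I$. We will show that $\beta_0$ annihilates $L_x$ for all $x$ in an open subset of $\Pi$. Two such spaces on a common line of direction $w_0$ span $V$. So this gives $\beta_0=0$, hence $Y=0$.

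\emph{Step 1: the equation at infinity.} Write $x=x_1w_0+x_2w_1$ in an orthonormal basis of $\Pi$, and put $\omega_1=\omega^0_{w_0}$, $\omega_2=\omega^0_{w_1}$, $\rho=\rho(w_0,w_1)$. By \eqref{killing}, the form-valued $1$-form $\omega$ on $\Pi$ is
\[
\omega=\omega_1\,dx_1+\omega_2\,dx_2+\rho\,(x_1dx_2-x_2dx_1).
\]
In the projective coordinates $y_1=x_2/x_1$, $y_2=1/x_1$ this reads
\[
y_2^2\,\omega=\alpha_1\,dy_1+\alpha_2\,dy_2,\qquad
\alpha_1=\rho+y_2\omega_2,\quad \alpha_2=-(\omega_1+y_1\omega_2).
\]
The arc $I$ is an interval of the axis $y_2=0$. By Lemma~\ref{lipschitz}, $L$ is Lipschitz on $y_2\ge0$ near this interval, with boundary values $E(w')$.

For small $|y_2|$ the form $\alpha_1$ is non-degenerate. Define $\Aa(y)\in\operatorname{End}V$ by $\alpha_1(\Aa\,\cdot,\cdot)=\alpha_2$, and let $\partial_i=\partial/\partial y_i$. Differentiating $\Aa=\alpha_1^{-1}\alpha_2$ gives
\begin{equation}\label{burgers}
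\partial_2\Aa=(\partial_1\Aa)\Aa .
\end{equation}
Since $L$ is Lagrangian for $\alpha_1$ and isotropic for $\alpha_2$, it is invariant under $\Aa$. By continuity this holds for $y_2=0$ as well. For a section $z$ of $L$ we have $\alpha_2(z,\cdot)=\alpha_1(\Aa z,\cdot)$, so \eqref{star} gives
\begin{equation}\label{holom}
\partial_2z-\partial_1(\Aa z)\in L .
\end{equation}

\emph{Step 2: the eigenvalues.} The eigenvalues of $\Aa(y)$ are the roots $\lambda$ of $q(\lambda,y_1+\lambda y_2)$, where
\[
q(\lambda,\mu)=\det(\omega_1+\mu\omega_2+\lambda\rho).
\]
For $y_1\in I$ and real $\lambda$, the form $\omega_1+y_1\omega_2+\lambda\rho$ is the Wronskian of a line with direction in $\Omega$. So for $y_2=0$ no root is real.

The polynomial $q$ has degree $2m$, and its coefficient of $\lambda^{2m}$ is $\det\rho\ne0$. Hence the product $q_0$ of its distinct irreducible factors has the same degree in $\lambda$ as its total degree. For all but finitely many $\mu$ the roots of $q_0(\cdot,\mu)$ are simple. Choose such a value in the interior of $I$, and a small disc $B$ centered at the corresponding point of the axis. On $B$ the roots of $q_0(\lambda,y_1+\lambda y_2)$ are smooth non-real functions. Implicit differentiation gives
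\begin{equation}\label{scalarburgers}
\partial_2\lambda=\lambda\,\partial_1\lambda .
\end{equation}
List them with repetitions as $\lambda_1,\dots,\lambda_N$, so that $\prod_i(\Aa-\lambda_i)=0$ on $B$.

\emph{Step 3: unique continuation.} Define complex covector fields on $B$ by $\beta_i=\beta_{i-1}(\Aa-\lambda_i)$. Then $\beta_N=0$. Every $\beta_i$ annihilates $L$ on the axis, since $\beta_0$ does and $L$ is $\Aa$-invariant. From \eqref{burgers} and \eqref{scalarburgers} one obtains by induction
\begin{equation}\label{transport}
\partial_2\beta_i-(\partial_1\beta_i)\Aa=c_i\beta_i,\qquad c_i=\partial_1(\lambda_1+\dots+\lambda_i).
\end{equation}

We show by descending induction that $\beta_i$ annihilates $L$ on the upper half $B^+$ of $B$. Assume this for $\beta_{i+1}$, so that $\beta_i\Aa=\lambda_{i+1}\beta_i$ on $L$. Choose a Lipschitz frame $z_1,\dots,z_m$ of $L$ on the closed half disc, smooth in the interior, and put $u=(\beta_i(z_1),\dots,\beta_i(z_m))$. By \eqref{transport},
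\[
\partial_2u_l-\partial_1(\lambda_{i+1}u_l)=\beta_i\big(\partial_2z_l-\partial_1(\Aa z_l)\big)+c_iu_l .
\]
By \eqref{holom}, the argument of $\beta_i$ on the right is a linear combination of the frame with bounded coefficients. Therefore
\[
|(\partial_2-\lambda_{i+1}\partial_1)u|\le C|u| .
\]
The map $u$ vanishes on the axis. Its extension by zero to $B$ is Lipschitz and satisfies the same inequality almost everywhere.

If $B$ is small, $\zeta=y_1+\lambda_{i+1}y_2$ is a complex coordinate on $B$. By \eqref{scalarburgers} it is annihilated by $\partial_2-\lambda_{i+1}\partial_1$, so this operator is a non-vanishing multiple of $\partial/\partial\bar\zeta$. Theorem~\ref{carleman} gives $u=0$. The case $i=0$ is what we had to prove.
\end{proof}

\begin{proposition}\label{tits}
Suppose that $\rho_\Pi$ is non-degenerate for some $t_0\in\TT$ and some plane $\Pi$ containing $w_0\in\Omega$. Then the cone and Tits topologies agree on a cone neighborhood of $\xi=\Xi(t_0,0,w_0)^+$.
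\end{proposition}

\begin{proof}
The hypothesis is open in $(t_0,w_0)$, the end point of $\Xi(t,x,w)$ does not depend on $x$, and the end point map $SX\to\rand$ is open. So it suffices to show that $\xi$ has cone neighborhoods of arbitrarily small Tits diameter.

Choose $w\in\Pi\cap\Omega$ at a small angle $\ep>0$ from $w_0$, and let $\eta=\Xi(t_0,0,w)^+$. Let $\Delta\subset X$ be a small $m$-dimensional disc transversal to $F_{t_0}$ at $p=\Phi_{t_0}(0)$. The vector at $q\in\Delta$ pointing to $\eta$ has the form $\Xi(t(q),x(q),w(q))$, with continuous dependence on $q$ and value $(t_0,0,w)$ at $p$. If $\Delta$ is small, each of the flats $F_{t(q)}$ meets it only once, so $q\mapsto t(q)$ is injective. Define
\[
\Psi:\Delta\times\Omega\to\rand,\qquad \Psi(q,u)=\Xi(t(q),0,u)^+ .
\]
We claim that this continuous map is injective near $(p,w_0)$.

Otherwise there are distinct pairs $(q_i,u_i)$ and $(q_i',u_i')$ tending to $(p,w_0)$ with the same image $\zeta_i$. Then $q_i\ne q_i'$, so $t_i=t(q_i)$ and $t_i'=t(q_i')$ are distinct. Both $F_{t_i}$ and $F_{t_i'}$ have $\eta$ and $\zeta_i$ in their boundary. Hence the convex function
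\[
x\mapsto \frac{d(\Phi_{t_i}(x),F_{t_i'})}{|t_i-t_i'|}
\]
is non-increasing in the directions $w(q_i)$ and $u_i$. Here $|t_i-t_i'|$ is measured in a chart of $\TT$. Along a subsequence these functions converge to $|Y|$ for some non-zero $Y\in V_{t_0}$. Then $Y\in E(w)\cap E(w_0)$, which contradicts Proposition~\ref{unique}.

The domain of $\Psi$ has dimension $m+k-1=n-1$. By invariance of domain, $\Psi$ maps small neighborhoods of $(p,w_0)$ onto cone neighborhoods of $\xi$. On a small enough one we have $\Td(\Psi(q,u),\eta)=\angle(u,w(q))<2\ep$, so its image has Tits diameter at most $4\ep$.
\end{proof}

\section{The degenerate case: walls and holonomy}\label{secdeg}

In this section we assume that $\rho_\Pi$ is degenerate for every $t\in\TT$ and every plane $\Pi$ containing $e_1$.

\begin{lemma}\label{focal}
Every such plane contains a vector $w\ne0$ such that all lines of direction $w$ in $\RR^k$ are focal. In particular $\dim V_w\ge2$.
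\end{lemma}

\begin{proof}
We have $V=E(e_1)\oplus E(-e_1)$, and both summands are isotropic for $\rho_\Pi$ and of dimension $m$. So the kernel of $\rho_\Pi$ contains a non-zero $Y\in E(e_1)$. The set of angles $\theta$ with $Y\in E(w_\theta)$ is closed and non-empty, and it misses the direction $-e_1$. Let $\theta_0$ be a boundary point of this set.

Suppose that some line $x_0+\RR w_{\theta_0}$ is not focal, and apply Lemma~\ref{lipschitz}. Let $z(\theta,s)$ be the orthogonal projection of $Y$ to $L(\theta,s)$, and let $\delta=\|Y-z\|$. Since $\rho_\Pi(z,\cdot)=\rho_\Pi(z-Y,\cdot)$, we obtain
\[
|\partial_\theta\delta|\le\dist(\partial_\theta z,L)\le C(\delta+s)
\]
wherever $\delta\ne0$. By Gronwall's lemma $\delta(\theta,s)\le C'(\delta(\theta_0,s)+s)$ for $\theta$ near $\theta_0$. The right side tends to $0$ with $s$. Thus $Y\in E(w_\theta)$ for all $\theta$ near $\theta_0$, a contradiction.

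So $w=w_{\theta_0}$ has the first property. For the second, take $Y_1\ne0$ vanishing on a line of direction $w$, and a point $x$ with $Y_1(x)\ne0$. A non-zero field vanishing on $x+\RR w$ is independent of $Y_1$, and both lie in $V_w$.
\end{proof}

\begin{proposition}\label{wall}
On some non-empty open subset of $\TT$ there is a smooth unit vector $\nu(t)\in\RR^k$ with $D\nu=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a hypersurface of singular directions.} Let $u\perp e_1$ be non-zero. The line $\RR(u+\lambda e_1)$ is focal in $F_t$ exactly when the map $Y\mapsto\nabla_{u+\lambda e_1}Y(0)$ on $L_0$ is singular. Its determinant is a polynomial in $\lambda$ of degree $m$ whose coefficients are smooth in $(t,u)$. Restrict to an open set on which the number of distinct complex roots is maximal, so that these roots are smooth functions.

For each root $\lambda$ consider the set where $\lambda$ is real and $\dim V_{u+\lambda e_1}\ge2$. These finitely many sets are closed by Lemma~\ref{kernels}, and they cover by Lemma~\ref{focal}. One of them has interior points. Shrinking further, we obtain a smooth hypersurface
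\[
\Sigma=\{(t,w):w=u+\lambda(t,u)e_1\}\subset\TT\times\RR^k
\]
on which $V_w$ is a smooth bundle of rank $d\ge2$. Its fibres $\Sigma_t$ are hypersurfaces of $\RR^k$.

Consider the tangent vectors $(\dot t,\dot w)$ of $\Sigma$ with $\dot t\in V_w$ and $Dw=0$. They form a space of dimension at least $d+(k-1)-k\ge1$, and its non-zero elements have $\dot t\ne0$. After shrinking $\Sigma$ again we can choose a nowhere zero smooth vector field of this kind, with flow $\psi_r$.

Along an orbit of $\psi_r$, the lines of direction $w$ in $F_t$ vary by bounded Jacobi fields. Indeed, the normal part lies in $V_w$, and the tangential part has slope $Dw=0$. Hence all these lines, in all the flats of one orbit, are parallel to each other.

Fix $(t,w)\in\Sigma$, let $Y\in V_w$ be the $\dot t$-component of the vector field there, and put
\[
A=\{a\in\RR^k:\nabla_aY=0\}.
\]
This subspace contains $w$. It does not contain $e_1$, because $Y\neq0$.

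\emph{Step 2: every curve $(t_s,w_s)$ in $\Sigma$ starting at $(t,w)$ has $Dw_s|_{s=0}\in A$.} Let $p_s=\Phi_{t_s}(0)$, let $v_s$ be the unit vector at $p_s$ in the direction $w_s$, and let $P_s=P(v_s)$. Let $b_s^\pm$ be the Busemann functions at $v_s^\pm$ which vanish at $p_s$, and put
\[
h_s(q)=\langle\exp_{p_s}^{-1}q,v_s\rangle .
\]
This function is smooth in $(s,q)$. Convexity of $b_s^\pm$ gives $-b_s^+\le h_s\le b_s^-$. Moreover
\begin{equation}\label{quadratic}
b_s^+(q)+b_s^-(q)\le C\,d(q,P_s)^2
\end{equation}
uniformly for $q$ in a compact set and small $s$. To see this, let $q'$ be the point of $P_s$ nearest to $q$, and let $q_\pm$ be the points at distance one from $q'$ on the parallel of $\sigma_{v_s}$ through $q'$. The left side of \eqref{quadratic} is at most $d(q,q_+)+d(q,q_-)-2$. This function of $q$ is smooth near $q'$ and attains its minimum $0$ there, which proves \eqref{quadratic}. In particular $h_0$ is affine on $P_0$.

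Let $K$ be the set of $q\in P_0$ with $d(q,P_s)=O(s)$. It is convex, and the bound is uniform on each segment in $K$. By \eqref{quadratic}, on such a segment $h_s$ is within $O(s^2)$ of a convex function and of a concave function. Since $h_0$ is affine, the smooth function $f=\partial_sh_s|_{s=0}$ is affine on $K$, and so on $\overline K$.

For small $r$, let $F^r$ be the flat of $\psi_r(t,w)$; thus $F^0=F_t$. By Step 1 the flat of $\psi_r(t_s,w_s)$ lies in $P_s$, and it depends smoothly on $s$. Hence $F^r\subset K$.

The relative interior of the closed convex set $\overline K$ is a totally geodesic submanifold, dense in $\overline K$ \cite[Theorem 1.6]{CG}. The gradient $Z$ of the restriction of $f$ to it is parallel. Extend $Z$ continuously to $\overline K$ by parallel transport along segments from an interior point. Any segment $c$ in $\overline K$ is a limit of interior segments. So $Z$ is a parallel Jacobi field along $c$, and $df(\dot c)=\langle Z,\dot c\rangle$.

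Every point of $F^r$ lies on a regular geodesic whose parallel Jacobi fields are tangent to $F^r$. Therefore $Z$ is a constant tangent field on each $F^r$. Since $Z$ is parallel along the segments joining $F^0$ to $F^r$, the first variation formula shows that its integral lines in these two flats stay at constant distance. Thus $d(\cdot,F^r)$ is constant on the integral lines of $Z$ in $F^0$. Dividing by $r$ and letting $r\to0$, we see that $|Y|$ is constant on these lines. So $Z|_{F^0}\in A$.

Finally, the gradient of $f$ at $p_0$ is the covariant derivative of $v_s$ at $s=0$. Hence $Z|_{F^0}=D(w_s/|w_s|)|_{s=0}$. As $w\in A$, Step 2 follows.

\emph{Step 3: the wall.} Step 2, applied to curves with $t_s=t$, shows that $A$ contains the hyperplane $T_w\Sigma_t$. So $A=T_w\Sigma_t$, and all non-zero $a$ in this hyperplane have $V_a\ne0$.

The vectors $a$ with $V_a\neq0$ lie in the zero set of a non-zero polynomial. Indeed, choose finitely many points $x_i$ such that $Y'\mapsto(\nabla_{e_1}Y'(x_i))_i$ is injective on $V$, and take a suitable maximal minor of $Y'\mapsto(\nabla_aY'(x_i))_i$. This zero set contains only finitely many hyperplanes. Hence $T_w\Sigma_t$ is locally independent of $w$, and it contains $w$. So locally $\Sigma_t$ is an open subset of a linear hyperplane $H_t$, which depends smoothly on $t$. By Step 2, the derivative $D$ of every section of $\Sigma$ lies in $H$. These sections span $H$, so $H$ is parallel, and so is its unit normal $\nu$.
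\end{proof}

\begin{proposition}\label{holonomy}
There is a vector $v=\Xi(t,0,w)$, with foot point $p$ say, and an open ball $B\subset S_pX$ arbitrarily close to $v$, such that the holonomy group of the cone $\{\sigma_{u}(s):u\in B,\ s>0\}$ is not transitive on the unit sphere.
\end{proposition}

\begin{proof}
Replace $\TT$ by the open set of Proposition~\ref{wall}, and define $\tau(t,x,w)=\langle w,\nu(t)\rangle$ on $\TT\times\RR^k\times\Omega$. If $\Xi$ maps a curve to a parallel vector field, then $Dw=0$ along the curve. So $\tau$ is constant along it. In other words, through any local inverse of $\Xi$, the function $\tau$ becomes a function on an open subset of $SX$ which is annihilated by horizontal vector fields. It is then annihilated by their brackets, that is, by the linear vector fields $R(a,b)$ on the unit tangent spheres.

Take $v=\Xi(t,0,w)$ with $w\ne\pm\nu(t)$. A local inverse of $\Xi$ gives a function $\tau_p$ near $v$ in $S_pX$, and $d\tau_p\ne0$ near $v$. For $u$ near $v$ let
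\[
\hh(u)=\{M\in\mathfrak{so}(T_pX): M\text{ annihilates }\tau_p\text{ in a neighborhood of }u\}.
\]
This is a Lie subalgebra, and $\hh(u)\subset\hh(u')$ for $u'$ close to $u$. Near a point where its dimension is maximal it is therefore constant. So $\hh(u)=\hh$ on some ball $B$. The orbits of $\hh$ in $B$ are tangent to the level sets of $\tau_p$, so the connected group generated by $\hh$ is not transitive.

Let $u\in B$ and $s>0$. The geodesic flow line of $u$ lifts under $\Xi$ for all times. By continuity, the parallel translates along $\sigma_u|_{[0,s]}$ of all vectors close enough to $u$ lift as well. Hence this parallel transport carries the germ of $\tau_p$ at $u$ to the germ of $\tau$ at $\dot\sigma_u(s)$. It follows that every curvature operator at $\sigma_u(s)$, transported back to $p$, lies in $\hh(u)=\hh$.

Trivialize $TX$ by parallel transport along the rays from $p$. In this gauge the connection form at a point is an integral of transported curvature operators along the ray to that point. So on the cone over $B$ it takes values in $\hh$, and the holonomy group of the cone lies in the group generated by $\hh$.
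\end{proof}

\section{Rigidity for groups with full limit set}\label{secrigid}

\begin{proof}[Proof of Theorem~\ref{structure}]
If the rank is $n$, then $X$ is flat and (a) holds. Otherwise let $v_0$ be the given regular vector. Choose $\TT$ and $\Omega$ so small that the end points of all vectors $\Xi(t,0,w)$ lie in the interior of $O$. If $\rho_\Pi$ is non-degenerate for some $t\in\TT$ and some plane containing $e_1$, then Proposition~\ref{tits} gives (b). If not, a suitable truncation of the cone in Proposition~\ref{holonomy}, together with its points at infinity, gives (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{analytic}]
Alternative (b) would give an open subset of the Tits boundary homeomorphic to $\RR^{n-1}$. So (a) holds. In a real analytic manifold all non-empty connected open sets have the same holonomy algebra \cite[Section II.10]{KN}. Now apply Theorem~\ref{berger}.
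\end{proof}

The following statement contains the Main Theorem.

\begin{theorem}\label{final}
Let $X$ be a Hadamard manifold of rank at least two and $\Gamma\subset\Is(X)$ a group. If the end point of some regular vector is an interior point of $\Lim$ in $\rand$, then $X$ is a product or a symmetric space of rank at least two.
\end{theorem}

\begin{proof}
Theorem~\ref{structure} provides a set $U$ with $\emptyset\ne U\cap\rand\subset\Lim$. Choose $\xi\in U\cap\rand$, a point $o\in X$, and $\gamma_i\in\Gamma$ with $\gamma_io\to\xi$.

Suppose that (a) holds. For each $R$, the ball of radius $R$ around $\gamma_io$ lies in $U$ when $i$ is large. So the holonomy group of the ball of radius $R$ around $o$ is not transitive. These connected Lie groups increase with $R$, and their union is the holonomy group of $X$. By dimension they are eventually equal to it. Theorem~\ref{berger} applies.

Suppose that (b) holds. We may assume $\gamma_i^{-1}o\to\eta\in\rand$. For $q\in X$ let $\zeta_q$ be the other end point of the geodesic from $\eta$ through $q$. The angle at $q$ between $\gamma_i^{-1}o$ and $\zeta_q$ tends to $\pi$. Hence the angle at $\gamma_i^{-1}o$ between $q$ and $\zeta_q$ tends to $0$. Applying $\gamma_i$ gives $\angle_o(\gamma_iq,\gamma_i\zeta_q)\to0$. Thus $\gamma_i\zeta_q\to\xi$ in the cone topology, and by (b) also in the Tits topology. For any $q,q'\in X$ we conclude that
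\[
\Td(\zeta_q,\zeta_{q'})=\Td(\gamma_i\zeta_q,\gamma_i\zeta_{q'})\to0 .
\]
So all geodesics issuing from $\eta$ are parallel, and $X$ splits off a line.
\end{proof}

\section{A quotient without closed rank one geodesics}\label{secexample}

It is classical that a homogeneous Hadamard manifold can have rank one although a transitive group of isometries fixes a point at infinity; see \cite{He}. We choose such a group with a quotient $\SL(2,\RR)$. This quotient lets us build a discrete subgroup with the same limit set.

Let $g_0$ be the symmetric metric on $X=\SL(3,\RR)/\SO(3)$, with base point $o$. Identify $T_oX$ with the traceless symmetric matrices, written in blocks as
\[
v=\begin{pmatrix}S&\mathbf n\\ \mathbf n^{T}&c\end{pmatrix},\qquad \mathbf n=\mathbf n(v)\in\RR^2 .
\]
Let $b$ be the Busemann function of the ray with direction $\operatorname{diag}(1,1,-2)$. The group
\[
G=\left\{\begin{pmatrix}A&y\\0&(\det A)^{-1}\end{pmatrix}: A\in \mathrm{GL}(2,\RR),\ \det A>0,\ y\in\RR^2\right\}
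\]
acts transitively on $X$ and preserves $db$. Fix $0<\lambda<1$ and give $X$ the complete $G$-invariant metric
\[
g_\lambda=g_0-(1-\lambda^2)\,db^2 .
\]

\begin{lemma}\label{model}
The metric $g_\lambda$ has non-positive curvature and a strong rank one geodesic. No element of $G$ translates a weak rank one geodesic non-trivially.
\end{lemma}

\begin{proof}
Write $g_0=db^2+h_b$, so that $g_\lambda=\lambda^2db^2+h_b$. The level sets of $b$ keep their intrinsic metrics. Their second fundamental form $Q=\Hess_{g_0}b\ge0$ and their unit normal are both divided by $\lambda$. The Gauss, Codazzi and Riccati equations therefore give
\[
R_\lambda(v,w,w,v)=R_0(v,w,w,v)-(\lambda^{-2}-1)\big(Q(v,v)Q(w,w)-Q(v,w)^2\big).
\]
Both terms on the right are non-positive. At $o$, the first is a negative multiple of $\|[v,w]\|^2$, and $Q(v,v)$ is a positive multiple of $|\mathbf n(v)|^2$. So the plane spanned by $v$ and $w$ has zero curvature only if $[v,w]=0$ and $\mathbf n(v),\mathbf n(w)$ are linearly dependent. Take
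\[
v=\begin{pmatrix}1&0&1\\0&-1&1\\1&1&0\end{pmatrix}.
\]
Its eigenvalues $0,\pm\sqrt3$ are distinct, so its centralizer in $T_oX$ is spanned by $v$ and $v^2-2I$. We have $\mathbf n(v)=(1,1)$ and $\mathbf n(v^2-2I)=(1,-1)$. Hence all planes containing $v$ are negatively curved, and $\sigma_v$ is strong rank one.

The gradient lines of $b$ are geodesics of $g_\lambda$. They have a common end point $\eta$ and are permuted transitively by $G$. So $G$ fixes $\eta$, and every geodesic ending at $\eta$ is a gradient line. The gradient line through $o$ lies in the orbit of the positive diagonal matrices. This orbit is the fixed point set of the diagonal matrices in $\SO(3)$, which preserve $g_\lambda$, so it is totally geodesic. It is flat, because $b$ is affine on it. Thus no geodesic ending at $\eta$ is weak rank one. Since $G$ fixes $\eta$, the last assertion follows from Lemma~\ref{ballmann}.
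\end{proof}

\begin{proof}[Proof of Theorem~\ref{closing}]
By Lemma~\ref{model} it suffices to find a discrete free subgroup of $G$ with full limit set. The homomorphism $G\to\SL(2,\RR)$, $g\mapsto\bar g=A/\sqrt{\det A}$, induces an equivariant Lipschitz map $\pi:X\to\HH^2$. Put $\bar o=\pi(o)$. We use two properties of $\pi$.

First, if $M\in\SL(2,\RR)$ and $M\bar o=\pi(q)$, there is $g\in G$ with $\bar g=M$ and $go=q$. This holds because $G$ is transitive and the stabilizer of $o$ maps onto that of $\bar o$.

Second, the images of the balls around $o$ exhaust $\HH^2$. By homogeneity, the image of any large ball contains a large disc. Let $U_1,U_2,\dots$ be open subsets of $\ganz$ which meet $\rand$ and include a neighborhood basis of every point of $\rand$. Each $U_j$ contains arbitrarily large balls, so $\pi(U_j\cap X)$ contains arbitrarily large discs.

A half plane will mean a closed half plane of $\HH^2$ together with its arc at infinity. We construct elements $g_j\in G$ and pairwise disjoint half planes $D_j^\pm$, all disjoint from the closed unit disc around $\bar o$, such that:
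\begin{enumerate}
\item[(i)] $\bar g_j$ maps the closure of the complement of $D_j^-$ onto $D_j^+$;
\item[(ii)] the orbit of $o$ under $\Gamma_j=\langle g_1,\dots,g_j\rangle$ meets $U_j$.
\end{enumerate}

Suppose this is done for the indices less than $j$. The closure $P$ of the complement of the half planes chosen so far is a fundamental domain for the Schottky group $\bar\Gamma_{j-1}$. Call a half plane \emph{free} if it is disjoint from those half planes and from the unit disc. Fix two disjoint free half planes $D',D''$ at the same distance $c$ from $\bar o$. Call $y\in\HH^2$ \emph{admissible} if it lies at depth $c$ in a free half plane which is disjoint from $D'$ or from $D''$. Such points exist, for instance in $D'$.

We claim that every sufficiently large disc contains a $\bar\Gamma_{j-1}$-translate of an admissible point. Otherwise there are discs of radius tending to infinity, with centers $y_i\in P$, which contain no admissible point. A subsequence of the $y_i$ converges to a point $y_\infty$, which must be at infinity. At most one side of $P$ ends at $y_\infty$. Move one unit from $y_i$, perpendicularly away from that side if there is one, and away from $\bar o$ if not. The half planes lying beyond the points reached, with boundary orthogonal to the motion, shrink to $y_\infty$. For large $i$ they are free and miss one of $D',D''$. So there is an admissible point at distance $1+c$ from $y_i$, a contradiction.

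By the claim there are $q\in U_j\cap X$ and $\gamma\in\Gamma_{j-1}$ such that $y=\pi(\gamma^{-1}q)$ is admissible. Let $D_j^+$ be the corresponding half plane, and let $D_j^-$ be one of $D',D''$ disjoint from it. The point $\bar o$ lies at depth $c$ in the complement of $D_j^-$. Hence some $M\in\SL(2,\RR)$ maps the closure of this complement onto $D_j^+$ and $\bar o$ to $y$. Choose $g_j$ with $\bar g_j=M$ and $g_jo=\gamma^{-1}q$. Then $\gamma g_jo\in U_j$, which completes the induction.

Let $\Gamma=\bigcup_j\Gamma_j$. By ping-pong, every non-trivial reduced word in the $\bar g_j$ moves $\bar o$ into one of the half planes, hence by more than $1$. So $\Gamma$ is free, and it is discrete because $\pi$ is Lipschitz. By (ii) its limit set is $\rand$.
\end{proof}

\end{document}
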